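# Freezing without neutral cycles: Hölder phase transitions for Fibonacci and Feigenbaum maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Rivera-Letelier asked whether the Fibonacci map $|x|^\ell+c$ has a phase transition for a Hölder potential when $\ell$ is large. We prove that it has one if and only if $\ell>2$. More precisely, some $\gamma$-Hölder potential has a phase transition if and only if the postcritical set has positive $\gamma$-dimensional Hausdorff measure. The same criterion holds on the Julia sets of Fibonacci polynomials and of infinitely renormalizable real quadratic polynomials of bounded type. We also show that typical periodic optimization fails for Lipschitz potentials on these quadratic Julia sets, and for Fibonacci maps of high order.

## 1. Introduction

### 1.1 Setting

Let $f(x)=|x|^\ell+c$ with $\ell>1$ and $c\in\mathbb R$. We consider three kinds of systems $f:X\to X$.

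* **(F)** $f$ is a Fibonacci map [LM], and $X=[c,f(c)]$.
* **(FC)** $f(z)=z^\ell+c$ is a real Fibonacci polynomial of even degree, and $X\subset\mathbb C$ is its Julia set.
* **(Q)** $f(z)=z^2+c$ is real and infinitely renormalizable of bounded type, and $X\subset\mathbb C$ is its Julia set. The Feigenbaum polynomial is an example.

The following facts are classical [LM, MS]. In each case $f|_X$ is topologically exact and all its cycles are repelling. The closure $K$ of the orbit of $0$ is a minimal Cantor set. It carries a unique invariant probability measure $\mu$, and $h(\mu)=0$.

Let $C^\gamma$, $0<\gamma\le1$, be the space of real $\gamma$-Hölder functions on $X$, with seminorm $|\cdot|_\gamma$. The pressure is
$$P(\varphi)=\sup_\nu\Big(h(\nu)+\int\varphi\,d\nu\Big),$$
where $\nu$ ranges over invariant probability measures on $X$. A potential $\varphi$ is *hyperbolic* if $P(\varphi)>\sup_\nu\int\varphi\,d\nu$. We write $S_n$ for Birkhoff sums, and
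$$d(x)=\operatorname{dist}(x,K),\qquad E(\nu)=\int d^\gamma\,d\nu,\qquad \chi(\nu)=\int\log|Df|\,d\nu .$$

### 1.2 The problem and previous results

Li and Rivera-Letelier [LR1] proved that all Hölder potentials are hyperbolic for an exact smooth interval map with non-flat critical points and only repelling cycles, provided $|Df^n(v)|\to\infty$ at each critical value $v$. They proved similar results for rational maps. They also showed that if pullbacks shrink like $n^{-\beta}$, then $\gamma$-Hölder potentials are hyperbolic for $\gamma>1/\beta$.

Neutral cycles are known to cause Hölder phase transitions. To find a transition without them, they posed the following problem [LR1, §1.1].

> **Problem.** Show that for the Fibonacci map of every sufficiently large order $\ell$ there are $C>0$ and $\gamma\in(0,1)$ such that $P(-Cd^\gamma)=0$.

To my knowledge this has remained open, and no Hölder phase transition was known for an exact smooth interval map or a rational map without neutral cycles. Related known transitions concern the unbounded potential $-t\log|Df|$, as in [D], or non-Hölder potentials on shift spaces, as in [BL].

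A related question is *typical periodic optimization* (TPO): is the maximizing measure periodic for an open dense set of potentials? Contreras [Co] proved this for Lipschitz potentials of expanding maps. Huang, Jenkinson, Xu and Zhang found counterexamples among subshifts [HJXZ1] and among $\beta$-transformations, which are discontinuous [HJXZ2]. See [JLS] for weaker moduli of continuity. I know of no earlier counterexample that is a topologically exact polynomial.

### 1.3 Results

**Theorem A.** *In each of the cases (F), (FC), (Q), and for each $\gamma\in(0,1]$, the following are equivalent.*

1. *The Hausdorff measure $\mathcal H^\gamma(K)$ is positive.*
2. *For all large $t$, $P(-td^\gamma)=0$ and $\mu$ is the only equilibrium state of $-td^\gamma$.*
3. *For some $\varphi\in C^\gamma$, the function $t\mapsto P(t\varphi)$ is not real-analytic on $(0,\infty)$.*
4. *Some $\varphi\in C^\gamma$ is not hyperbolic.*

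*Moreover, $\dim_HK=0$ for Fibonacci maps with $\ell\le2$, and $0<\dim_HK<1$ in all other cases.*

Thus the Problem has a positive solution exactly when $\ell>2$, and the critical Hölder exponent is $\dim_HK$. For the Feigenbaum polynomial this is the dimension of the Feigenbaum attractor, numerically about $0.538$. Lipschitz potentials never have a phase transition, even for the Fibonacci maps with a wild attractor [BKNS].

A remark in [LR1, §1.1] asserts that there is no transition for $\ell$ slightly larger than $2$. Theorem A corrects this; see Remark 10.

**Theorem B.** *Exclude Fibonacci maps with $\ell\le2$. There is $\gamma_0=\gamma_0(f)\in(0,1]$ such that, for each $\gamma\le\gamma_0$, there is $C$ with*
$$\Big|\int\psi\,d\nu-\int\psi\,d\mu\Big|\le C|\psi|_\gamma\,E(\nu)\tag{1}$$
*for all $\psi\in C^\gamma$ and all invariant $\nu$. One can take $\gamma_0=1$ in case (Q), and in cases (F), (FC) when $\ell$ is large.*

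*Consequently, the non-periodic measure $\mu$ is the unique maximizing measure of $-d^\gamma+\psi$ whenever $|\psi|_\gamma<1/C$. In particular, TPO fails in $C^\gamma$.*

**Theorem C.** *Suppose $\mathcal H^\gamma(K)>0$ and $\gamma\le\gamma_0$. There is a convex Lipschitz function $\Theta:C^\gamma\to\mathbb R$, satisfying $\Theta(\varphi-td^\gamma)=\Theta(\varphi)-t$, with the following properties.*

* *$\{\Theta>0\}$ is the set of hyperbolic potentials.*
* *On the nonempty open convex set $\{\Theta<0\}$, the only equilibrium state is $\mu$.*
* *$\{\Theta=0\}$ is a Lipschitz graph over a closed hyperplane. It is exactly the set of $\varphi$ for which $t\mapsto P(\varphi+t\psi)$ fails to be analytic at $0$ for some $\psi\in C^\gamma$.*

For Fibonacci maps of intermediate order, I do not know whether the restriction $\gamma\le\gamma_0$ is needed in Theorem C. Theorem A has no such restriction.

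### 1.4 Method

The starting idea is due to Coronel and Rivera-Letelier [CR]. For an intermittent map, the inequality $|\psi(x)-\psi(0)|\le|\psi|_\gamma x^\gamma$ lets one model potential, $-x^\gamma$, dominate every Hölder perturbation. Convexity then gives the phase diagram.

We replace the neutral fixed point by the Cantor set $K$. Pointwise domination fails, since $\psi$ need not be constant on $K$. We prove the integrated version (1), together with the bound $h(\nu)\le CE(\nu)$. Both come from a Peierls-type estimate (Lemma 4): an orbit can approach $K$ abruptly, but it pays a definite cost at each scale as it leaves.

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for two-sided bounds. All such constants, including those in $O(\cdot)$, depend only on the system and on $\gamma$. "Koebe" means the distortion theorems for univalent maps or for maps with negative Schwarzian derivative [MS].

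## 2. Bounded nests

Let $b$ be the positive fixed point of $f$, and let $U_0=(-b,b)$. A symmetric open interval $U\subset U_0$ is *nice* if the forward orbit of $\partial U$ avoids $U$. In that case $U$ is a component of the real set $\bigcup_{j\ge0}f^{-j}(U)$. Every other component is mapped diffeomorphically onto a component, and the first entry time to $U$ is constant on components [Ma].

Fix nice intervals $U_0\supsetneq U_1\supsetneq\cdots$. A *piece of level $n$* is a component of $\bigcup_{j\ge0}f^{-j}(U_n)$ that meets $K$. By minimality, these pieces form a finite disjoint cover of $K$.

Each piece $J$ of level $n$ has a *landing map* $\pi_J:J\to U_n$, given by the first entry. It is a diffeomorphism, and it is the identity if $J=U_n$. For $m\ge n$, it sends the level-$m$ pieces in $J$ onto distinct level-$m$ pieces in $U_n$.

For $y\in K$, let $J_n(y)$ be the level-$n$ piece containing $y$. Put
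$$r_n(y)=|J_n(y)|,\qquad D_n=\sum_{J\text{ of level }n}|J|^\gamma .$$

A *block of level $n$* is a segment $y,fy,\dots,f^{R-1}y$, where $y\in K\cap U_n$ and $R$ is its first return time to $U_n$. Its points lie in distinct level-$n$ pieces. Since $K$ is minimal, every point of $K$ lies on a block of each level, and every point of $K\cap U_n$ is the return point $f^Ry$ of a block.

The nest is *bounded* if there are $\kappa>0$ and $N\in\mathbb N$ such that the following hold for all $n\ge1$.

* **(B1)** The set $f(U_n)$ lies in a piece of level $n-1$. Each block of level $n$ visits $U_{n-1}$ at most $N$ times, and visits every piece of level $\max(n-N,0)$.
* **(B2)** For each level-$n$ piece $J$, the inverse branch $\pi_J^{-1}$ extends to a diffeomorphic inverse branch on $(1+\kappa)U_n$.
* **(B3)** Each level-$(n+1)$ piece in $U_n$ has length between $\kappa|U_n|$ and $(1-\kappa)|U_n|$. Also, $\operatorname{dist}(K\cap U_n,\partial U_n)\ge\kappa|U_n|$.

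We verify these conditions in Sections 4 and 5. Until then, assume the nest is bounded.

By (B2) and Koebe, landing maps have uniformly bounded distortion. So (B3) transfers to all pieces: there are $0<\theta_0<\theta_1<1$ and $\eta>0$ such that
$$\theta_0\le \frac{r_{n+1}(y)}{r_n(y)}\le\theta_1,\qquad \operatorname{dist}(y,\partial J_n(y))\ge\eta\, r_n(y)\qquad(n\ge0,\ y\in K).\tag{2}$$
Together with (B1), this gives
$$D_{n+1}\asymp D_n,\qquad \sum_{z\in\mathcal B}r_n(z)^\gamma\asymp D_n\quad\text{for each block $\mathcal B$ of level }n.\tag{3}$$

**Lemma 1.** *For a bounded nest:*

(i) *$\mathcal H^\gamma(K)>0$ if and only if $\inf_nD_n>0$;*

(ii) *$D_m\gtrsim D_n(|U_m|/|U_n|)^\gamma$ for $m\ge n$;*

(iii) *$\dim_HK<1$.*

*Proof.* For $m\ge n$, let $Z_{n,m}=\sum_B(|B|/|U_n|)^\gamma$, summed over the level-$m$ pieces $B\subset U_n$. Bounded distortion gives, for each level-$n$ piece $J$,
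$$\sum_{B\subset J,\ B\text{ of level }m}|B|^\gamma\lesssim|J|^\gamma Z_{n,m}.\tag{4}$$

Given a level-$m$ piece $B\subset U_n$, choose a level-$n$ block $y_0,\dots,y_{R-1}$ whose return point is in $B$. Consider the $R$ distinct pieces $J_m(y_1),\dots,J_m(y_{R-1}),B$. Each is sent onto $B$ by its level-$n$ landing map, so different $B$ give disjoint families. By bounded distortion and (3), the $\gamma$-th powers of their lengths sum to $\asymp(|B|/|U_n|)^\gamma D_n$. Hence
$$D_m\gtrsim D_nZ_{n,m}.\tag{5}$$
Keeping only $B=U_m$ gives (ii).

Since $\mathcal H^\gamma(K)\le\liminf D_n$, one direction of (i) is clear. Suppose $\inf D_n>0$. For each level-$m$ piece $B$, place mass $|B|^\gamma/D_m$ at a point of $K\cap B$. By (4) and (5), a piece $J$ of level $n\le m$ receives mass $\lesssim|J|^\gamma/D_n\lesssim|J|^\gamma$. Each $K\cap J$ is open and closed in $K$. So a weak limit $\sigma$ of these probability measures satisfies $\sigma(J)\lesssim|J|^\gamma$ for all pieces. In particular, $\sigma$ has no atoms.

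Let $A\subset K$ be a Borel set with at least two points. Pick $y\in A$, and let $n$ be maximal with $A\subset J_n(y)$. By (2), $\operatorname{diam}A\ge\eta\theta_0r_n(y)$. Thus $\sigma(A)\lesssim(\operatorname{diam}A)^\gamma$, and the mass distribution principle gives $\mathcal H^\gamma(K)>0$.

For (iii), choose $k$ with $\theta_1^k<\eta/2$. By (2), the level-$(n+k)$ pieces in a level-$n$ piece $J$ stay at distance at least $\eta|J|/2$ from $\partial J$, and each has length at least $\theta_0^k|J|$. Hence
$$D_{n+k}\le(1-\eta)\,\theta_0^{k(\gamma-1)}D_n .$$
So $D_n\to0$ for some $\gamma<1$. ∎

## 3. The cost of staying near $K$

### 3.1 Stages

For $y\in K$, let $T_n(y)$ be the second smallest $j\ge0$ with $f^jy\in U_n$. The segment $y,\dots,f^{T_n(y)-1}y$ consists of a passage to $U_n$, possibly empty, followed by one block. Note that $T_0=1$.

Below, points and balls are real in case (F) and complex otherwise.

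**Lemma 2.** *There are $\delta_0,C_0>0$ such that, if $n\ge1$, $y\in K$, $|x-y|\le\delta_0r_n(y)$ and $0\le j\le T_n(y)$, then*
$$|Df^j(x)|\le C_0\frac{r_n(f^jy)}{r_n(y)},\qquad \frac{|f^jx-f^jy|}{r_n(f^jy)}\le C_0\frac{|x-y|}{r_n(y)} .$$

*Proof.* The second bound follows by integrating the first. The segment splits into at most three steps: a landing, one iterate from $U_n$, and another landing. After decreasing $\delta_0$, it suffices to treat each step separately.

Consider a landing from $z\in K$, and let $g=\pi_{J_n(z)}^{-1}$. Let $\Delta$ be $U_n$ in the real case, and the disk with diameter $U_n$ in the complex case. In the complex case all critical values of iterates of $f$ are real. So by (B2), $g$ extends univalently to $(1+\kappa)\Delta$, and so does each $f^j\circ g$ up to the landing time. In both cases Koebe gives
$$|D(f^j\circ g)|\asymp r_n(f^jz)/|U_n|\quad\text{on }\Delta .$$
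By Koebe and (B3), $g(\Delta)$ contains a ball about $z$ of radius $\gtrsim r_n(z)$. The required bound holds on this ball.

Now let $z\in K\cap U_n$. By (2) and (B1),
$$r_n(fz)\gtrsim r_{n-1}(fz)\ge|f(U_n)|\asymp|U_n|^\ell .$$
So for $|x-z|\le|U_n|$ we have $|Df(x)|\lesssim|U_n|^{\ell-1}\lesssim r_n(fz)/r_n(z)$. ∎

Fix $\delta\in(0,\delta_0]$ with $2C_0\delta<\eta$. For $x\in X\setminus K$, choose a nearest point $y(x)\in K$. Define the *level* $L(x)$ as the largest $n\ge1$ with $d(x)\le\delta r_n(y(x))$, or $0$ if there is none. By (2),
$$d(x)\asymp r_{L(x)}(y(x)).\tag{6}$$

Suppose the orbit of $x$ avoids $K$, and put $n=L(x)$ and $y=y(x)$. The *stage* starting at $x$ has length $\tau$, defined as follows.

* If $L(f^jx)>n$ for some $1\le j\le T_n(y)$, then $\tau$ is the first such $j$. The stage is called *rising*.
* Otherwise $\tau=T_n(y)$. The stage is called *complete*.

Stages resemble the binding periods of Benedicks and Carleson, with an arbitrary orbit in $K$ in place of the critical orbit.

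**Lemma 3.** *There is a constant $N_1$ such that, for $0\le j\le\tau$,*
$$|f^jx-f^jy|\lesssim r_n(f^jy),\qquad y(f^jx)\in J_n(f^jy),\qquad L(f^jx)\ge n-N_1 .$$
*Also $|Df^\tau(x)|\lesssim r_n(f^\tau y)/r_n(y)$. If the stage is complete, then $S_\tau(d^\gamma)(x)\gtrsim D_n$.*

*Proof.* For $n=0$ we have $\tau=1$ and $d(x)\asymp1$, and all claims are immediate.

Let $n\ge1$ and $y'=y(f^jx)$. Lemma 2 gives the derivative bound and $|f^jx-f^jy|\le C_0\delta r_n(f^jy)$. Hence $|y'-f^jy|<\eta r_n(f^jy)$, and $y'\in J_n(f^jy)$ by (2). It follows that $d(f^jx)\le C_0\delta r_n(y')$. So $L(f^jx)\ge n-N_1$ as soon as $C_0\theta_1^{N_1}\le1$.

In a complete stage $L(f^jx)\le n$, and therefore
$$d(f^jx)>\delta r_{n+1}(y')\ge\delta\theta_0r_n(f^jy).$$
The segment $y,\dots,f^{\tau-1}y$ contains a block, so (3) gives the last claim. ∎

### 3.2 The main estimate

Let $\nu\ne\mu$ be ergodic. Then $\nu(K)=0$. Choose $x$ whose orbit avoids $K$ and whose Birkhoff averages converge to the $\nu$-integral for all continuous functions and for $\log|Df|$.

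Cut the orbit into consecutive stages, starting at times $0=t_0<t_1<\cdots$. Write
$$\tau_k=t_{k+1}-t_k,\quad x_k=f^{t_k}x,\quad n_k=L(x_k),\quad y_k=y(x_k),\quad z_k=f^{\tau_k}y_k .$$
By Lemma 3,
$$J_{n_k}(z_k)=J_{n_k}(y_{k+1}).\tag{7}$$

For some $\varepsilon>0$, the orbit visits $\{d>\varepsilon\}$ infinitely often. The level is bounded on this set. By Lemma 3, there is therefore an infinite set $I\subset\mathbb N$ on which $n_i$ is bounded.

Give the $k$-th stage the weight
$$w_k=\sum_{m=\min(n_k,n_{k+1})}^{\max(n_k,n_{k+1})}D_m .$$

**Lemma 4.** $\displaystyle\limsup_{i\in I,\ i\to\infty}\frac1{t_i}\sum_{k<i}w_k\lesssim E(\nu)$.

*Proof.* Put $F(n)=D_0+\dots+D_n$. Since $D_n\asymp D_{n+1}$, there is $C_1$ such that every rising stage satisfies
$$w_k\le C_1\big(F(n_{k+1})-F(n_k)\big).$$
For a complete stage, $n_k-N_1\le n_{k+1}\le n_k$. Lemma 3 then gives
$$w_k+C_1\big(F(n_k)-F(n_{k+1})\big)\lesssim D_{n_k}\lesssim S_{\tau_k}(d^\gamma)(x_k).$$
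Summing over both kinds of stage,
$$\sum_{k<i}w_k\le C_1\big(F(n_i)-F(n_0)\big)+C\,S_{t_i}(d^\gamma)(x).$$
The first term is bounded for $i\in I$. Divide by $t_i$. ∎

**Proposition 5.** *If $\inf_nD_n>0$, then $h(\nu)\lesssim E(\nu)$ for every invariant $\nu$.*

*Proof.* By ergodic decomposition and $h(\mu)=0$, we may assume that $\nu\neq\mu$ is ergodic. Lemma 3, (6), (7) and (2) give
$$|Df^{\tau_k}(x_k)|\,\frac{d(x_k)}{d(x_{k+1})}\lesssim\frac{r_{n_k}(y_{k+1})}{r_{n_{k+1}}(y_{k+1})}\le\theta_0^{-|n_{k+1}-n_k|}.$$
Since $\inf D_n>0$, we have $1+|n_{k+1}-n_k|\lesssim w_k$. Taking logarithms and summing,
$$\log|Df^{t_i}(x)|\le\log\frac{d(x_i)}{d(x)}+C\sum_{k<i}w_k .$$
Lemma 4 gives $\chi(\nu)\le CE(\nu)$. Now apply Ruelle's inequality $h(\nu)\le2\max(\chi(\nu),0)$ [Ru]. ∎

For Theorem B we need a Denjoy–Koksma type condition.

**(DK)** *If $\psi\in C^\gamma$ and $\int\psi\,d\mu=0$, then the sum of $\psi$ over any level-$n$ block is $O(|\psi|_\gamma D_n)$.*

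For any fixed finite set of levels this is automatic, because $\sup|\psi|\lesssim|\psi|_\gamma$.

**Proposition 6.** *Condition (DK) implies (1).*

*Proof.* We may assume that $\int\psi\,d\mu=0$, that $|\psi|_\gamma\le1$, and that $\nu\ne\mu$ is ergodic. For $y\in K$ put $u_n(y)=S_e\psi(y)$, where $e\ge0$ is the first entry time of $y$ to $U_n$. These functions have three properties.

(a) If $y,y'\in K$ lie in the same level-$n$ piece, then $|u_n(y)-u_n(y')|\le D_n$. Indeed, their orbits pass through the same distinct pieces until they land.

(b) $|u_{n+1}-u_n|\lesssim D_n$. By (B1), the difference is a sum over at most $N$ level-$n$ blocks, and (DK) applies.

(c) If $0\le j\le T_n(y)$, then $S_j\psi(y)=u_n(y)-u_n(f^jy)+O(D_n)$. The error is zero for $j\le e$. Otherwise it is the sum over one block.

By Lemma 3,
$$|S_{\tau_k}\psi(x_k)-S_{\tau_k}\psi(y_k)|\lesssim\sum_{j<\tau_k}r_{n_k}(f^jy_k)^\gamma\le2D_{n_k}.$$
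By (7), (a) and (b), $u_{n_k}(z_k)=u_{n_{k+1}}(y_{k+1})+O(w_k)$. Combining these with (c),
$$S_{\tau_k}\psi(x_k)=u_{n_k}(y_k)-u_{n_{k+1}}(y_{k+1})+O(w_k).$$
Sum over $k<i$. The main terms telescope, and $u_{n_i}(y_i)$ is bounded for $i\in I$. Dividing by $t_i$ and using Lemma 4 gives $|\int\psi\,d\nu|\lesssim E(\nu)$. ∎

## 4. Fibonacci maps

### 4.1 Known facts

Let $\alpha<0$ be the orientation-reversing fixed point, and let $U_1=(\alpha,-\alpha)\subset X$. Let $U_{n+1}$ be the component containing $0$ of the domain of the first return map to $U_n$. This is the *principal nest*. Put
$$q_1=2,\quad q_2=3,\quad q_{n+2}=q_{n+1}+q_n,\qquad \lambda_n=|U_{n+1}|/|U_n| .$$
We use the following results.

* **Combinatorics** [LM, Ly]. For $n\geq1$, exactly two return domains to $U_n$ meet $K$. One is $U_{n+1}$, with return time $q_{n+1}$. The other is an interval $V_{n+1}$ with return time $q_n$, mapped diffeomorphically onto $U_n$. Moreover,
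$$f^{q_{n+1}}(U_{n+2})\subset V_{n+1},\qquad f^{q_n}(K\cap V_{n+1})\subset U_{n+1}.$$
* **Real bounds** [Ma]. $\sup_n\lambda_n<1$.
* **Decay of geometry** [Sh]. If $1<\ell\le2$, then $\lambda_n\to0$. See also [LM, KN].
* **Bounds for large order** [BKNS]. There is a universal $a_0>0$ such that, for each sufficiently large $\ell$ and all large $n$,
$$|f^{q_{n+1}}(0)/f^{q_n}(0)|^\ell\ge a_0 .\tag{8}$$

Call a level-$n$ block *central* or *lateral* according as it starts in $U_{n+1}$ or in $V_{n+1}$. A central block of level $n+1$ is a central block of level $n$ followed by a lateral one. A lateral block of level $n+1$ is a central block of level $n$. Kac's formula reads
$$\int\psi\,d\mu=\int_{U_{n+1}}S_{q_{n+1}}\psi\,d\mu+\int_{V_{n+1}}S_{q_n}\psi\,d\mu .\tag{9}$$

For $n\ge2$, the sets $f^j(U_n)$ with $0\le j<q_n$ lie in distinct pieces of level $n-1$. Hence
$$\operatorname{osc}_{U_n}S_{q_n}\psi\le|\psi|_\gamma D_{n-1}.\tag{10}$$

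### 4.2 Geometry

Bounded geometry for $\ell>2$ is due to Keller and Nowicki [KN]. We derive the form we need.

**Lemma 7.** *If $\ell>2$, the principal nest is bounded. If $\ell\le2$, then $D_n\to0$ for every $\gamma>0$.*

*Proof.* Let $A_n=J_n(f(0))$. Then $f(U_{n+1})\subset A_n$. For $n\ge3$, each level-$n$ block contains both kinds of level-$(n-2)$ block, so it visits all pieces of that level. It follows that (B1) holds with $N=3$.

To prove (B2), let $n\ge2$ and pull back $U_{n-1}$ along a landing orbit $J,fJ,\dots,f^eJ=U_n$. Suppose the pullback containing $f^jJ$ contains $0$ for some $j<e$. Then it lies in the central return domain $U_n$, which contradicts $f^jJ\cap U_n=\emptyset$. So $\pi_J^{-1}$ extends to $U_{n-1}$, and the real bounds give (B2). For $n=1$ there are finitely many landing maps, and each is a diffeomorphism near the closure of its piece. Thus landing maps have uniformly bounded distortion for every $\ell>1$.

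Let $g_n=f^{q_{n+1}}|_{U_{n+1}}=\pi_{A_n}\circ f$. Its image contains $g_n(V_{n+2})=U_{n+1}$ and accumulates on $\partial U_n$, so it covers half of $U_n$. Therefore
$$|A_n|\asymp|f(U_{n+1})|\asymp|U_{n+1}|^\ell,\qquad |Dg_n|\lesssim\lambda_n^{-1}.\tag{11}$$

The level-$(n+1)$ pieces in $U_n$ are $U_{n+1}$ and one interval $W_{n+1}\subset V_{n+1}$. We have $W_{n+1}=\pi_{A_n}(A_{n+1})$, so
$$|W_{n+1}|/|U_n|\asymp\lambda_{n+1}^\ell.\tag{12}$$
Each piece of level $n\ge1$ contains at most two pieces of the next level. By bounded distortion,
$$D_{n+1}\lesssim(\lambda_n^\gamma+\lambda_{n+1}^{\ell\gamma})D_n .$$
For $\ell\le2$, decay of geometry now gives $D_n\to0$.

Let $\ell>2$ and $n\ge2$. Since $g_{n-1}(W_{n+1})=U_{n+1}$, (11) gives $|W_{n+1}|\gtrsim\lambda_{n-1}|U_{n+1}|$. With (12),
$$\lambda_{n+1}^\ell\gtrsim\lambda_n\lambda_{n-1}.$$
So $s_n=-\log\lambda_n$ satisfies $\ell s_{n+1}\le s_n+s_{n-1}+C$. By induction, $s_n\le\max\{s_1,s_2,C/(\ell-2)\}$. The length bounds in (B3) follow from this, (12), the real bounds, and $|W_{n+1}|\le|U_n|/2$.

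Finally, $g_{n-1}$ sends $V_{n+1}$ onto $U_n$ and sends $\partial U_n$ into $\partial U_{n-1}$. By (11) and the real bounds,
$$\operatorname{dist}(V_{n+1},\partial U_n)\gtrsim\lambda_{n-1}|U_{n-1}|=|U_n| .$$
The real bounds give the same estimate for $U_{n+1}$. This proves (B3) for $n\ge2$. For $n=1$ it holds after decreasing $\kappa$, since $K\cap U_1$ is compact. ∎

### 4.3 Potentials

**Lemma 8.** *Let $\ell>1$. If some $\varphi\in C^\gamma$ satisfies $P(\varphi)=\int\varphi\,d\mu$, then $\inf_nD_n>0$.*

*Proof.* Normalize so that $P(\varphi)=\int\varphi\,d\mu=0$. The intervals $V_{n+1}$ and $-V_{n+1}$ lie in $U_n$ and have disjoint closures. Since $f$ is even, $f^{q_n}$ maps both onto $U_n$. So $f^{q_n}$ has an invariant measure on $\overline{U_n}$ of entropy at least $\log2$, and
$$0=q_nP(\varphi)\ge\log2+\inf_{U_n}S_{q_n}\varphi .$$
By (10), for $n\ge2$,
$$\sup_{U_n}S_{q_n}\varphi\le|\varphi|_\gamma D_{n-1}-\log2 .$$
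The two integrals on the right of (9), with $\psi=\varphi$, cannot both be negative. Hence $|\varphi|_\gamma\max(D_{n-1},D_n)\ge\log2$. Since $D_n\le2D_{n-1}$, the claim follows. ∎

**Lemma 9.** *If $\ell>2$, then (DK) holds for all sufficiently small $\gamma$. If $\ell$ is large, it holds for all $\gamma\in(0,1]$.*

*Proof.* Put $\mu_n=\mu(U_n)$ and $\rho=(\sqrt5-1)/2$. A central block of level $n+1$ visits $V_{n+1}$ once, and a lateral one never does. By (9), $\mu(V_{n+1})=\mu_{n+2}$. So $\mu_n=\mu_{n+1}+\mu_{n+2}$. The positive solutions of this recurrence are multiples of $\rho^n$.

Let $\int\psi\,d\mu=0$ and $|\psi|_\gamma\le1$, and put $\sigma_n=S_{q_n}\psi(0)$. By (10), each level-$n$ block sum equals $\sigma_n$ or $\sigma_{n+1}$ up to $O(D_n)$. Dividing (9) by $\mu_{n+1}$ gives
$$\sigma_{n+1}=-\rho\sigma_n+O(D_n),\qquad\text{hence}\qquad|\sigma_n|\lesssim\sum_{k\le n}\rho^{n-k}D_k .$$

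Suppose there is $a>0$ with $a^\gamma>\rho$ and $|U_n|\gtrsim a^{n-k}|U_k|$ for all $k\le n$. Lemma 1(ii) then gives $D_k\lesssim a^{-\gamma(n-k)}D_n$. So $|\sigma_n|\lesssim D_n$, and (DK) holds.

For small $\gamma$, take $a=\theta_0$. For large $\ell$, note that $f^{q_n}(0)\in U_{n-1}\setminus U_n$, so $|f^{q_n}(0)|\asymp|U_n|$. By (8) we may take $a=a_0^{1/\ell}$. Once $\ell$ is large, $a^\gamma>\rho$ for all $\gamma\le1$. ∎

**Remark 10.** By (11),
$$|Df^{q_{n+1}}(f(0))|\lesssim\frac{|U_n|}{|A_n|}\,|U_n|^{\ell-1}\asymp\lambda_n^{-\ell}.$$
This is bounded for every $\ell>2$. So the hypothesis $|Df^n(f(0))|\to\infty$ of [LR1, Theorem A] fails for all such $\ell$, contrary to the remark in [LR1, §1.1]. What [KN] extends beyond $\ell=2$ is the existence of an absolutely continuous invariant probability measure. The theorems of [LR1] are unaffected.

## 5. Infinitely renormalizable quadratic polynomials

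In case (Q), let $1=p_0<p_1<\cdots$ be the renormalization periods. The ratios $p_{n+1}/p_n$ are bounded. Let $U_n$ be the interior of the $n$-th restrictive interval. Its endpoints are $\pm\beta_n$, where $\beta_n$ is a repelling fixed point of $f^{p_n}$. The interval $U_n$ is nice, and there are $p_n$ pieces of level $n$, one containing each $f^j(U_n)$, $0\le j<p_n$.

We use Sullivan's bounds [Su]; see [MS, Chapter VI] and [LY].

* **Real bounds.** Condition (B2) holds.
* **Complex bounds.** For large $n$, the map $f^{p_n}$ has a quadratic-like restriction $\Omega_n'\to\Omega_n$ with modulus bounded below. Its Julia set $\Lambda_n$ satisfies $U_n\subset\Lambda_n\subset X$ and $\operatorname{diam}\Lambda_n\lesssim|U_n|$.

**Lemma 11.** *The nest is bounded, and (DK) holds for all $\gamma\in(0,1]$. If some $\varphi\in C^\gamma$ satisfies $P(\varphi)=\int\varphi\,d\mu$, then $\inf_nD_n>0$.*

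*Proof.* Condition (B1) is immediate. Let $g=f^{p_n}|_{U_n}$ and $p=p_{n+1}/p_n$. The piece containing $f(U_n)$ has length at least $|U_n|^2/4$. By (B2) and Koebe,
$$|Dg(x)|\lesssim|x|/|U_n|\le1 .$$
Since $|Dg^p(\beta_{n+1})|\ge1$ and $p$ is bounded, $|U_{n+1}|\gtrsim|U_n|$.

Each level-$(n+1)$ piece in $U_n$ is mapped onto $U_{n+1}$ by some $g^j$ with $j<p$, so its length is also $\gtrsim|U_n|$. There are at least two such pieces, which gives the upper length bound in (B3). By symmetry, $\operatorname{dist}(U_{n+1},\partial U_n)\gtrsim|U_n|$. The maps $g^j$, $j<p$, are uniformly Lipschitz and send $\partial U_n$ into itself. So all these pieces are at distance $\gtrsim|U_n|$ from $\partial U_n$. This proves (B3).

For $1\le j\le p_n$, the map $f^{p_n-j}:f^j(\Omega_n')\to\Omega_n$ is univalent. By the complex bounds and Koebe, $\operatorname{diam}f^j(\Lambda_n)\lesssim r_n(f^j0)$. Hence
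$$\operatorname{osc}_{\Lambda_n}S_{p_n}\psi\lesssim|\psi|_\gamma D_n .$$
If $\int\psi\,d\mu=0$, Kac's formula gives $\int_{U_n}S_{p_n}\psi\,d\mu=0$. Therefore
$$\sup_{\Lambda_n}|S_{p_n}\psi|\lesssim|\psi|_\gamma D_n .$$
This proves (DK).

Finally, $f^{p_n}|_{\Lambda_n}$ has entropy $\log2$. If $P(\varphi)=\int\varphi\,d\mu=0$, it follows that
$$0=p_nP(\varphi)\ge\log2-C|\varphi|_\gamma D_n$$
for all large $n$. ∎

## 6. Proofs of the theorems

We use two known results on Hölder potentials. They apply to rational maps on their Julia sets, and to topologically exact $C^3$ interval maps with non-flat critical points and only repelling cycles.

* **(H1)** A Hölder potential is hyperbolic if and only if all its equilibrium states have positive Lyapunov exponent. See [IR] for rational maps and [Li] for interval maps.
* **(H2)** If $\varphi,\psi$ are Hölder and $\varphi$ is hyperbolic, then $t\mapsto P(\varphi+t\psi)$ is real-analytic near $0$. See [LR2] for interval maps, and [SUZ] with [LR1, §2] for rational maps.

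**Lemma 12.** *In all three cases, a Hölder potential $\varphi$ is hyperbolic if and only if $P(\varphi)>\int\varphi\,d\mu$.*

*Proof.* Necessity is clear. For sufficiency, by (H1) and ergodic decomposition, it is enough to show that $\chi(\nu)>0$ for every ergodic $\nu\ne\mu$.

Choose a ball $B=B(x_*,r)$ with $x_*\in X$, $\nu(B)>0$ and $B(x_*,2r)\cap K=\emptyset$. Let $x\in X$ and $f^nx\in B$. All critical values of $f^n$ lie in $K$, so the corresponding inverse branch is defined on $B(x_*,2r)$.

If $|Df^n(x)|\le2$, Koebe shows that the image of this branch contains $B(x,r')$, with $r'>0$ independent of $x$ and $n$. Then $f^n(B(x,r')\cap X)$ misses $K$. By exactness and compactness, this forces $n<n_0$ for a fixed $n_0$.

Now cut a $\nu$-typical orbit at every $n_0$-th visit to $B$. The derivative along each resulting segment exceeds $2$. Hence $\chi(\nu)\ge\nu(B)(\log2)/n_0>0$. ∎

**Proof of Theorem A.** For Fibonacci maps with $\ell\le2$, Lemma 7 gives $D_n\to0$ for every $\gamma$. So $\mathcal H^\gamma(K)=0$ and $\dim_HK=0$.

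In all other cases the nest is bounded. The number of level-$n$ pieces grows at least exponentially, and each has length at least $\theta_0^n|U_0|$. So $D_n\to\infty$ for small $\gamma$. Lemma 1 gives $0<\dim_HK<1$.

*1 ⇒ 2.* By the above, the nest is bounded, and Lemma 1 gives $\inf D_n>0$. Proposition 5 gives
$$h(\nu)-tE(\nu)\le(C-t)E(\nu).$$
For $t>C$ and $\nu\ne\mu$ this is negative, since $E(\nu)>0$. For $\nu=\mu$ the left side is zero.

*2 ⇒ 3.* The continuous function $t\mapsto P(-td^\gamma)$ equals $h_{\rm top}(f|_X)>0$ at $t=0$ and vanishes for large $t$. So it is not analytic on $(0,\infty)$.

*3 ⇒ 4.* This follows from (H2).

*4 ⇒ 1.* By Lemma 12, $P(\varphi)=\int\varphi\,d\mu$. Lemma 8 or Lemma 11 gives $\inf D_n>0$. This excludes Fibonacci maps with $\ell\le2$. So the nest is bounded, and Lemma 1 gives $\mathcal H^\gamma(K)>0$. ∎

**Proof of Theorem B.** Inequality (1) follows from Proposition 6 and Lemmas 7, 9 and 11. If $C|\psi|_\gamma<1$ and $\nu\ne\mu$, then
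$$\int(\psi-d^\gamma)\,d\nu-\int(\psi-d^\gamma)\,d\mu\le(C|\psi|_\gamma-1)E(\nu)<0 .$$
So $\mu$ is the unique maximizing measure. ∎

**Proof of Theorem C.** We adapt the convexity argument of [CR]. Define
$$\Theta(\varphi)=\sup_{\nu\ne\mu}\frac{h(\nu)+\int\varphi\,d\nu-\int\varphi\,d\mu}{E(\nu)} .$$
By Proposition 5 and (1), this is a finite supremum of uniformly Lipschitz affine functions. So $\Theta$ is convex and Lipschitz. Clearly $\Theta(\varphi-td^\gamma)=\Theta(\varphi)-t$.

We have $\Theta(\varphi)>0$ exactly when $P(\varphi)>\int\varphi\,d\mu$. By Lemma 12 this means that $\varphi$ is hyperbolic, and then (H2) gives analyticity along every line through $\varphi$.

On the open set $\{\Theta<0\}$, the measure $\mu$ is the only equilibrium state. There $P(\varphi)=\int\varphi\,d\mu$, which is linear in $\varphi$.

If $\Theta(\varphi)=0$, then $P(\varphi-td^\gamma)-\int\varphi\,d\mu$ is positive for $t<0$ and zero for $t\ge0$. So it is not analytic at $0$.

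Finally, fix $x_*\in X\setminus K$ and let $H=\{\varphi\in C^\gamma:\varphi(x_*)=0\}$. Then $C^\gamma=H\oplus\mathbb R\,d^\gamma$, and
$$\{\Theta=0\}=\{\varphi-\Theta(\varphi)d^\gamma:\varphi\in H\}$$
is a Lipschitz graph over $H$. ∎

## References

[BKNS] H. Bruin, G. Keller, T. Nowicki, S. van Strien, *Wild Cantor attractors exist*, Ann. of Math. 143 (1996). The real bounds are restated in arXiv:math/9402215, Theorem 3.1.

[BL] H. Bruin, R. Leplaideur, *Renormalization, freezing phase transitions and Fibonacci quasicrystals*, arXiv:1309.7934.

[Co] G. Contreras, *Ground states are generically a periodic orbit*, Invent. Math. 205 (2016).

[CR] D. Coronel, J. Rivera-Letelier, *Phase diagram for intermittent maps*, arXiv:2504.07864.

[D] N. Dobbs, *Renormalisation-induced phase transitions for unimodal maps*, arXiv:0712.3023.

[HJXZ1] W. Huang, O. Jenkinson, L. Xu, Y. Zhang, *Typical periodic optimization for dynamical systems: symbolic dynamics*, Invent. Math. (2026), arXiv:2603.07224.

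[HJXZ2] W. Huang, O. Jenkinson, L. Xu, Y. Zhang, *Beta-shifts without typical periodic optimization*, arXiv:2610.03619.

[IR] I. Inoquio-Renteria, J. Rivera-Letelier, *A characterization of hyperbolic potentials of rational maps*, Bull. Braz. Math. Soc. 43 (2012), arXiv:1109.0646.

[JLS] Y. Jiang, Z. Li, Y. Sun, *Typical periodic optimization and freezing phase transition: Dini potentials and beyond*, arXiv:2610.31327.

[KN] G. Keller, T. Nowicki, *Fibonacci maps re(aℓ)visited*, Ergodic Theory Dynam. Systems 15 (1995).

[Li] H. Li, *Equivalent characterizations of hyperbolic Hölder potential for interval maps*, Proc. Amer. Math. Soc. 143 (2015), arXiv:1307.1297.

[LR1] H. Li, J. Rivera-Letelier, *Equilibrium states of weakly hyperbolic one-dimensional maps for Hölder potentials*, Comm. Math. Phys. 328 (2014). Cited from arXiv:1210.0521.

[LR2] H. Li, J. Rivera-Letelier, *Equilibrium states of interval maps for hyperbolic potentials*, Nonlinearity 27 (2014), arXiv:1210.6952.

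[LM] M. Lyubich, J. Milnor, *The Fibonacci unimodal map*, J. Amer. Math. Soc. 6 (1993).

[Ly] M. Lyubich, *Combinatorics, geometry and attractors of quasi-quadratic maps*, Ann. of Math. 140 (1994).

[LY] M. Lyubich, M. Yampolsky, *Dynamics of quadratic polynomials: complex bounds for real maps*, Ann. Inst. Fourier 47 (1997).

[Ma] M. Martens, *Distortion results and invariant Cantor sets of unimodal maps*, Ergodic Theory Dynam. Systems 14 (1994).

[MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[Ru] D. Ruelle, *An inequality for the entropy of differentiable maps*, Bol. Soc. Brasil. Mat. 9 (1978).

[Sh] W. Shen, *Decay of geometry for unimodal maps: an elementary proof*, Ann. of Math. 163 (2006).

[Su] D. Sullivan, *Bounds, quadratic differentials, and renormalization conjectures*, AMS Centennial Publications II, 1992.

[SUZ] M. Szostakiewicz, M. Urbański, A. Zdunik, *Fine inducing and equilibrium measures for rational functions of the Riemann sphere*, Israel J. Math. 210 (2015).
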